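\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\sM}{\mathsf M}
\newcommand{\sB}{\mathsf B}
\newcommand{\gE}{\mathfrak E}
\newcommand{\gz}{\mathfrak z}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Anharmonic non-acoustic chain]{Diffusive hydrodynamic limit for a non-acoustic chain of anharmonic oscillators}
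\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a chain of oscillators whose potential energy is a smooth function of the curvature, with second derivative bounded between two positive constants. The Hamiltonian dynamics is perturbed by a local noise, of arbitrary positive intensity, that acts on curvatures and momenta and conserves curvature, momentum and energy. Starting far from equilibrium, we prove a law of large numbers for the three conserved fields in the diffusive scaling, for as long as the limit is a classical solution. The limit is a nonlinear thermo-viscoelastic Euler--Bernoulli system, with finite and positive viscosity and thermal conductivity. We also prove that the transport coefficients are continuously differentiable, so that classical solutions exist. For even potentials and purely thermal data this gives the nonlinear heat equation for all times.
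\end{abstract}

\maketitle

\section{Introduction}

In one dimension, conservation of momentum usually goes together with anomalous transport of heat. For harmonic chains with a random exchange of momenta this is a theorem \cite{BBO,JKO}. Komorowski and Olla \cite{KO} found an exception. When the potential energy is a quadratic function of the curvature $k_x$, the chain carries no sound. The expected profiles of curvature, momentum and energy then evolve diffusively, according to a damped beam equation and a heat equation with a viscous source. They conjectured that this picture persists for a nonlinear interaction $V(k_x)$, even without noise; see also \cite{O}.

At the diffusive scale, nonlinear interactions have been hard to treat even with noise. The Euler limit of an anharmonic chain is known \cite{BEO}. Diffusive limits out of equilibrium have been obtained for harmonic chains \cite{B07,S,KOS}. For an anharmonic chain, Olla and Sasada \cite{OS} derived the equilibrium fluctuations of the energy. Their potential is close to a quadratic one, and their noise acts on both positions and momenta and conserves only the energy. They left the nonlinear limit open, and it is still described as open in \cite{KOS}. The currents are not gradients, and their squares grow like the square of the energy, which the entropy does not control.

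Here we prove the nonlinear diffusive limit for the non-acoustic chain, for every smooth $V$ with $0<c_-\le V''\le c_+$. The noise is that of \cite{KO}, with intensity $\ga>0$, together with a noise of the kind used in \cite{OS}, with intensity $\ga'>0$. Both intensities can be arbitrarily small. In terms of the load $\tau$, the temperature $T$ and the entropy $S$, the macroscopic equations are
\begin{equation}\label{intro}
\begin{split}
\partial_tk&=-\partial_y^2p+\ga'\partial_y^2\tau,\\
\partial_tp&=\partial_y^2\tau+\partial_y(\nu\,\partial_yp+\sigma\,\partial_yT),\\
T\partial_tS&=\partial_y(\kappa\,\partial_yT)-T\partial_y(\sigma\,\partial_yp)+\nu(\partial_yp)^2+\ga'(\partial_y\tau)^2 .
\end{split}
\end{equation}
The coefficients $\nu,\sigma,\kappa$ are functions of $(\tau,T)$. Two features of the harmonic chain thus survive the nonlinearity:
\begin{enumerate}
\item heat conduction is normal although momentum is conserved, and $\kappa$ stays bounded away from $0$ and $\infty$ as $\ga'\to0$;
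\item mechanical and thermal modes evolve on the same time scale, and mechanical energy is continuously converted into heat.
\end{enumerate}
The proof needs $\ga'>0$. The case of a noise acting on the momenta alone, and the deterministic conjecture of \cite{KO}, are not settled here.

The Wigner distributions used in \cite{KO} satisfy closed equations only for linear forces. We use instead Yau's relative entropy method \cite{Y}, combined with Varadhan's non-gradient method \cite{V,KL} as in \cite{FUY}. Three obstacles have to be removed.

The first is large energies. A pointwise inequality (Lemma \ref{large}) bounds the sum of their squares by a term linear in the energy plus a divergence. The divergence can be absorbed by the entropy production unless a macroscopic amount of energy concentrates in a short interval. We kill the process when this happens. The killing enters the entropy balance with a favourable sign, which shows at the same time that it is unlikely.

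The second is the regularity of the transport coefficients. For a system, as opposed to a scalar equation, their continuity is not enough for the argument. Differentiability is known for certain lattice gases \cite{B02,N} and for particle systems with Poisson equilibria \cite{GGMN}, by methods tied to those state spaces. We deduce it from a rate of convergence of the periodic approximations that beats the scale $L^{-1/2}$ of the density fluctuations. Rates with a small exponent were obtained for other models in \cite{GGM,FGW}. We reach the exponent $2/3$ by a compactness argument in the spirit of Avellaneda and Lin \cite{AL}.

The third is a spectral gap, uniform in the three conserved quantities and with no closeness to the harmonic case. For this we follow the recursion of Carlen, Carvalho and Loss \cite{CCL} and Caputo \cite{C}.

The model and the results are in Sections \ref{s2} and \ref{s3}. Section \ref{s5} contains the tools, among them Propositions \ref{gap}, \ref{closed} and \ref{reg}. With these we prove the hydrodynamic limit in Section \ref{s6}. The three propositions are proved in Sections \ref{s7}--\ref{s9}, and the form of the equations is derived in Section \ref{s10}.

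\section{The dynamics}\label{s2}

\subsection{Non-acoustic chain of anharmonic oscillators}
The site $x\in\T_N=\mathbb Z/N\mathbb Z$ carries a curvature and a momentum, $\omega_x=(k_x,p_x)\in\R^2$. We assume that
\begin{equation}\label{V}
V\in C^\infty(\R),\qquad 0<c_-\le V''\le c_+<\infty ,
\end{equation}
and, without loss of generality, that $V(0)=V'(0)=0$. Let
\[
e_x=\tfrac12p_x^2+V(k_x),\qquad u_x=(k_x,p_x,e_x).
\]
With $\Delta$ the lattice Laplacian, the Hamiltonian equations are $\dot k_x=-\Delta p_x$ and $\dot p_x=\Delta V'(k_x)$. Put
\begin{gather*}
w_x=p_{x+1}-p_x,\qquad v_x=V'(k_{x+1})-V'(k_x),\\
\partial^k_x=\partial_{k_{x+1}}-\partial_{k_x},\qquad \partial^p_x=\partial_{p_{x+1}}-\partial_{p_x}.
\end{gather*}
The Liouville operator is then $\sum_xZ_x$, where $Z_x=w_x\partial^k_x-v_x\partial^p_x$.

\subsection{Conservative noise}
The field $Y_x=w_x\partial^p_{x-1}-w_{x-1}\partial^p_x$ is the rotation of three neighbouring momenta used in \cite{KO}. We fix $\ga,\ga'>0$ and consider the diffusion $\omega(t)$ with generator
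\begin{equation}\label{gen}
\mathcal L=\sum_{x\in\T_N}\Big(Z_x+\frac\ga2Y_x^2+\frac{\ga'}2Z_x^2\Big).
\end{equation}
The last term adds a white noise to the strength of each bond. The fields $Y_x$ and $Z_x$ are divergence free and conserve the sum of $u$ over the sites on which they act. Energy surfaces are compact, so the process is defined for all times.

\subsection{Stationary Gibbs distributions}
For $\la=(\tau/T,\,p/T,\,-1/T)$ with $T>0$, the product measure
\[
\prod_x\exp\{\la\cdot u_x-\mathcal G(\la)\}\,dk_x\,dp_x
\]
is stationary. Here $\mathcal G$ is the normalization, $\tau$ is the mean of $V'(k_x)$ and $p$ is the mean of $p_x$. The mean $m=\nabla\mathcal G(\la)$ of $u_x$ defines a diffeomorphism onto
\[
\cO=\{(k,p,e):\ e>p^2/2+V(k)\}.
\]
We denote the measure by $\mu_m$ and its expectation by $\av{\cdot}_m$, and regard $\la,\tau,T$ as functions of $m$. The covariance matrix of $u_x$ is $\chi(m)=\nabla^2\mathcal G(\la)$.

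\subsection{Initial data}
Let $\T=\R/\mathbb Z$. For a continuous profile $U_0:\T\to\cO$, let $\mu^N_{U_0}$ be the product measure whose marginal at $x$ is that of $\mu_{U_0(x/N)}$. We assume that the law $\mu^N$ of $\omega(0)$ has relative entropy
\begin{equation}\label{init}
H(\mu^N\,|\,\mu^N_{U_0})=o(N).
\end{equation}

\section{Formulation of the main results}\label{s3}

Let $\nu,\sigma,\kappa$ be the coefficients defined in \eqref{coef} below. The conservative form of \eqref{intro}, for $U=(k,p,e)$, is
\begin{equation}\label{pde}
\begin{split}
\partial_tk&=\partial_yj_k,\qquad j_k=\ga'\partial_y\tau-\partial_yp,\\
\partial_tp&=\partial_yj_p,\qquad j_p=\partial_y\tau+\nu\,\partial_yp+\sigma\,\partial_yT,\\
\partial_te&=\partial_y\big(\tau j_k+pj_p+\kappa\,\partial_yT-\sigma T\,\partial_yp\big).
\end{split}
\end{equation}
A \emph{classical solution} is a solution in $C^{1,2}([0,t_0]\times\T;\cO)$. Let $\theta_x$ denote the shift, $\theta_xu_0=u_x$.

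\begin{thm}\label{main}
Let $U$ be a classical solution of \eqref{pde}, and assume \eqref{init} with $U_0=U(0,\cdot)$. Let $h$ be a measurable function of the sites in a finite set $I$, with $|h|\le C(1+\sum_{x\in I}e_x)$. Then for every $t\in[0,t_0]$ and $\varphi\in C(\T)$,
\[
\frac1N\sum_{x\in\T_N}\varphi\Big(\frac xN\Big)\,\theta_xh\big(\omega(N^2t)\big)\longrightarrow\int_\T\varphi(y)\av{h}_{U(t,y)}\,dy
\]
in probability. In particular, the empirical profiles of curvature, momentum and energy converge to $U(t,\cdot)$.
\end{thm}

\begin{thm}\label{coeffs}
The coefficients $\nu,\sigma,\kappa$ depend only on $(\tau,T)$. They are continuously differentiable, and their derivatives are locally H\"older continuous with exponent $1/4$. With a constant $C$ depending only on $c_\pm$,
\begin{equation}\label{bounds}
\frac\ga C\le\kappa\le C\Big(\ga+\ga'+\frac1\ga\Big),\qquad 3\ga\le\nu\le3\ga+C\ga',\qquad T\sigma^2\le C\ga'\kappa .
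\end{equation}
For every $U_0\in C^{2+\alpha}(\T;\cO)$, $\alpha>0$, there is a classical solution with initial value $U_0$, for some $t_0>0$.
\end{thm}

By \eqref{bounds}, as $\ga'\to0$ the viscosity tends to the value $3\ga$ found in \cite{KO}, and $\sigma$ tends to zero.

\begin{cor}\label{heat}
Let $V$ be even, and assume \eqref{init} with $U_0=(0,0,e_0)\in C^{2+\alpha}(\T;\cO)$. Then the conclusion of Theorem \ref{main} holds for all $t\ge0$, with $U=(0,0,e)$ and
\[
\partial_te=\partial_y\big(\kappa(0,T)\,\partial_yT\big).
\]
\end{cor}

\section{Some basic notation}\label{s4}

Constants $C,c>0$ may change from line to line. Except in the proof of \eqref{bounds}, they may depend on $\ga,\ga'$ as well as on $c_\pm$. We write $\av{\cdot,\cdot}_m$ and $\|\cdot\|_m$ for the scalar product and the norm of $L^2(\mu_m)$, on $\mathbb Z$ or on a torus, and often drop $m$. Under $\mu_m$ the logarithm of the density of $\omega_0$ has Hessian comparable to $-1/T$. Hence, uniformly in $m\in\cO$,
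\begin{equation}\label{mom}
\big\langle\exp\{c\,e_0/\av{e_0}_m\}\big\rangle_m\le2 .
\end{equation}

For a set of sites $I$, let $E_I$ be the conditional expectation under $\mu_m$ given $(\omega_x)_{x\in I}$. If $I$ is finite, let $\cH_I=\sum_{x\in I}e_x$ and $\bar u_I=|I|^{-1}\sum_{x\in I}u_x$. The level sets of $\bar u_I$ are the \emph{fibres} of $I$, and $Q_I$ is the average over the fibre with respect to the microcanonical measure. The operator $Q_I$ does not depend on $m$. We put $Q_x=Q_{\{x,x+1\}}$ and $s_x=\cH_{[x-1,x+1]}$.

Every $F\in L^2(\mu_m)$ is an orthogonal sum of \emph{components} indexed by finite sets $B$ (the Hoeffding decomposition). The component on $B$ depends only on the sites of $B$ and has mean zero in each of them. The operator $E_I$ keeps the components with $B\subset I$.

Along $Z_x$, the difference $k_{x+1}-k_x$ moves as an oscillator in an even potential whose second derivative is bounded above and below. The orbits are therefore periodic, with periods in $[c,C]$, and half a period exchanges $\omega_x$ and $\omega_{x+1}$. The time average over the orbit is $Q_x$. Let $\cK_xF$ be the primitive of $F-Q_xF$ along the orbit that has zero average:
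\begin{equation}\label{K}
Z_x\cK_x=\cK_xZ_x=1-Q_x .
\end{equation}
On each orbit $\cK_x$ is antisymmetric, and it is uniformly bounded in $L^2$ and in $L^\infty$. Define
\begin{gather*}
X_x=\Big(\sqrt{\ga/2}\,Y_x,\ \tfrac12\sqrt{\ga'}Z_{x-1},\ \tfrac12\sqrt{\ga'}Z_x\Big),\\
\ba_x=\operatorname{diag}\Big(1,\ 1-\tfrac2{\ga'}\cK_{x-1},\ 1-\tfrac2{\ga'}\cK_x\Big),
\end{gather*}
and $\ba=\ba_0$. Then
\begin{equation}\label{div}
\mathcal L^*=\sum_xX_x\cdot\ba_xX_x,\qquad\mathcal L=\sum_xX_x\cdot\ba_x^*X_x,\qquad\ba_x+\ba_x^*=2 .
\end{equation}

For an interval $I$, let $I^\circ$ be $I$ without its endpoints, and let $\cD_I(F)=\sum_{x\in I^\circ}\|X_xF\|^2$. The measure here is $\mu_m$ or a microcanonical one. For $x\in I^\circ$ the operators $X_x$ and $\ba_x$ commute with $E_I$ and with multiplication by functions of $\bar u_I$. Derivatives are taken in the weak sense. By Friedrichs' lemma, smooth compactly supported functions are dense in the corresponding Sobolev spaces.

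Let $F^{xy}$ be $F$ with $\omega_x$ and $\omega_y$ exchanged. Writing this exchange as a product of nearest neighbour ones, we get
\begin{equation}\label{move}
\|F-F^{xy}\|^2\le C|I|\,\cD_I(F),\qquad x,y\in I,\quad|I|\ge3 .
\end{equation}

\section{Correctors and the transport matrix}\label{s5}

\subsection{Microcanonical estimates}
Let $\tilde u_x=\chi(m)^{-1/2}(u_x-m)$.

\begin{prop}\label{gap}
Let $I=[1,n]$.
\begin{enumerate}
\item[(i)] For $n\ge3$, on every fibre of $I$ we have $\operatorname{Var}(F)\le Cn^2\cD_I(F)$.
\item[(ii)] Fix $j$ and let $n$ be large. On the fibre $\bar u_I=m$, the law of $(\omega_1,\dots,\omega_j)$ has a density with respect to $\mu_m$ that is bounded by $C$ and equals $1+O\big(n^{-1}(1+\sum_{i\le j}|\tilde u_i|^2)\big)$, uniformly in $m\in\cO$.
\item[(iii)] If $h=h(\omega_1)$ is orthogonal to $1$ and $u_1$ in $L^2(\mu_m)$, then $\|Q_Ih\|_m\le Cn^{-1}\|h\|_m$, locally uniformly in $m$.
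\end{enumerate}
\end{prop}

The proof is in Section \ref{s7}.

\subsection{Large energies}

\begin{lm}\label{large}
Let $I$ be an interval of $n\ge3$ sites and let $M\ge0$. There are functions $g_x$ of the sites of $I$, indexed by the bonds $(x,x+1)$ of $I$, such that
\begin{gather}
\sum_{x\in I}e_x^2\one_{e_x>M}\le C\Big(M+\frac{\cH_I}n\Big)\sum_{x\in I}e_x\one_{e_x>M}+\sum_xZ_xg_x,\label{pointwise}\\
|g_x|\le C\cH_I\,(e_x+e_{x+1})\one_{e_x+e_{x+1}>M}.\notag
\end{gather}
Moreover, on every fibre of $I$ and for every $x\in I$,
\begin{equation}\label{weight}
\av{e_xF^2}\le C\cH_I\big(n^{-1}\|F\|^2+\cD_I(F)\big).
\end{equation}
\end{lm}

\begin{proof}
Let $I=[1,n]$, $a_x=(e_x-M)_+$ and $s=e_x+e_{x+1}$. Along an orbit of $Z_x$ the difference $e_{x+1}-e_x$ changes sign, and its derivative is at most $Cs$ in absolute value. Therefore $Q_x(e_xe_{x+1})\ge cs^2$. Since $a_xa_{x+1}\ge e_xe_{x+1}-Ms$, we obtain
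\[
s^2\one_{s\ge CM}\le CQ_x(a_xa_{x+1})=Ca_xa_{x+1}-CZ_x\cK_x(a_xa_{x+1}).
\]
The function $\cK_x(a_xa_{x+1})$ satisfies the bound required of $g_x$. The sites with $M<e_x<CM$ are covered by the first term on the right of \eqref{pointwise}. It remains to bound $\sum_xa_xa_{x+1}$.

For $x\le n/2$ write $a_{x+1}=a_y+\sum_{z=x+1}^{y-1}(a_z-a_{z+1})$ and average over $y\in(x,n]$. For $x>n/2$ do the same with $a_x$ and $y\in[1,x]$. This gives
\[
\sum_xa_xa_{x+1}\le\frac{C\cH_I}n\sum_xa_x+\sum_zb_z(a_z-a_{z+1}),
\]
where $|b_z|\le\cH_I$ and $b_z$ does not depend on $\omega_z,\omega_{z+1}$. Since $Q_z(a_z-a_{z+1})=0$, each term of the last sum equals $Z_z[b_z\cK_z(a_z-a_{z+1})]$. This proves \eqref{pointwise}.

Now take $M=0$, multiply by $F^2$ and integrate over the fibre. For $A=\sum_x\av{e_x^2F^2}$ we find
\[
A\le Cn^{-1}\cH_I^2\|F\|^2+C\cH_I(A\,\cD_I(F))^{1/2},
\]
hence $A\le C\cH_I^2(n^{-1}\|F\|^2+\cD_I(F))$. Finally, $e_x-\cH_I/n$ is a linear combination of the functions $Z_z\cK_z(e_z-e_{z+1})$ with coefficients bounded by $1$. Its integral against $F^2$ is thus at most $C(A\,\cD_I(F))^{1/2}$, and \eqref{weight} follows.
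\end{proof}

\subsection{Forms and correctors}
We now work on $\mathbb Z$. A \emph{form} is an element $\xi\in L^2(\mu_m;\R^3)$, and we write $\xi_x=\theta_x\xi$. Let $\mathcal R$ be the reflection $\omega_x\mapsto\omega_{-x}$. It acts on forms by $\mathcal R\xi=(-\xi^1,\xi^3,\xi^2)\circ\mathcal R$, so that $X_0(F\circ\mathcal R)=\mathcal RX_0F$ and $\mathcal R\ba=\ba\mathcal R$. A function or a form is \emph{odd} if $\mathcal R$ changes its sign. An odd function of the sites of a symmetric interval has mean zero on every fibre.

Let $\mathcal C$ be the linear span of the odd functions that are smooth and compactly supported in finitely many sites. Put
\[
Df=X_0\sum_x\theta_xf,
\]
and let $\gE$ be the closure of $D\mathcal C$. An odd form $\xi$ is \emph{closed} if for every interval $I$ there is $F_I\in L^2$, depending on the sites of $I$, such that
\begin{equation}\label{pot}
X_xF_I=E_I\xi_x,\qquad x\in I^\circ .
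\end{equation}
By Proposition \ref{gap}(i) the closed forms make up a closed subspace, and it contains $\gE$. Let $P_m$ be the orthogonal projection onto it.

We treat triples of forms as rows, to be multiplied on the right by vectors or matrices. The two basic triples are
\begin{gather*}
\Xi^0=X_0\sum_xx\,u_x=X_0(u_1-u_{-1}),\\
G=-\frac1{\sqrt{\ga'}}\big(0,\ \cK_{-1}(u_0-u_{-1}),\ \cK_0(u_1-u_0)\big).
\end{gather*}
Both are odd and bounded by $C(1+s_0)$. By \eqref{K} and integration by parts,
\begin{equation}\label{G}
X_0\cdot G=-\tfrac12(u_1-u_{-1}),\qquad G\perp\gE,\qquad\av{G_a,\Xi^0_b}=\chi_{ab}.
\end{equation}
We write $\Xi^f=\Xi^0+Df$ for $f\in\mathcal C^3$. By the Lax--Milgram lemma there is a unique triple $\Xi=\Xi(m)$, the \emph{corrector}, such that
\[
\Xi_b-\Xi_b^0\in\gE,\qquad\ba\Xi_b\perp\gE,\qquad b=1,2,3 .
\]
The \emph{transport matrix} is
\begin{equation}\label{M}
\sM_{ab}(m)=\av{\Xi^0_a,\ba\Xi_b}_m=\av{\Xi_a,\ba\Xi_b}_m,
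\end{equation}
and we put $\sB=\chi^{-1}\sM$. For $b\in\R^3$ we have $b\cdot\sM b=\|\Xi b\|^2\ge|\chi b|^2/\|G\|^2$, so $\sM$ is positive definite, locally uniformly in $m$. Replacing $\ba$ by $\ba^*$ gives a corrector $\Xi^*$ and the transposed matrix, because $\sM_{ab}=\av{\Xi^*_a,\ba\Xi_b}$. With $b^p=(0,1,0)$ and $b^q=(-\tau,-p,1)$ we define
\begin{equation}\label{coef}
\nu=T^{-1}b^p\cdot\sM b^p,\qquad\sigma=T^{-2}b^p\cdot\sM b^q,\qquad\kappa=T^{-2}b^q\cdot\sM b^q .
\end{equation}
We check in Section \ref{s10} that \eqref{pde} is the system
\begin{equation}\label{pde2}
\partial_tU=\partial_y\big(\sM(U)\,\partial_y\la(U)\big).
\end{equation}

\begin{prop}\label{closed}
Every closed odd form belongs to $\Xi^0\R^3+\gE$. Consequently $P_m(\ba\Xi-G\sB)=0$.
\end{prop}

\begin{prop}\label{reg}
The matrix $\sM$ is continuously differentiable on $\cO$, and its derivative is locally H\"older continuous with exponent $1/4$.
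\end{prop}

These are proved in Sections \ref{s8} and \ref{s9}.

\subsection{Fluctuation--dissipation decomposition}
Let $J$ be an odd form of polynomial growth that depends on the sites of $[-s,s]$, $s\ge1$. For $l\ge s$ and $\Lambda=[-l-s,l+s]$, define the following function of $\bar u_\Lambda$:
\[
\Sigma_l(J)=\frac1{2l+1}\sup_FQ_\Lambda\Big[2\sum_{|x|\le l}J_x\cdot X_xF-\sum_{x\in\Lambda^\circ}|X_xF|^2\Big].
\]
It lies between $0$ and $(2l+1)^{-1}\sum_{|x|\le l}Q_\Lambda|J_x|^2$. For a triple we add the three values.

\begin{lm}\label{var}
Suppose that $\|P_mJ\|_m<\delta$ at $m=m_0$. Then there are a neighbourhood of $m_0$ and an $l_0$ such that, in this neighbourhood and for all $l\ge l_0$,
\[
\|P_mJ\|_m\le C\delta,\qquad\av{\Sigma_l(J)}_m\le C\delta^2 .
\]
The constant $C$ is absolute.
\end{lm}

\begin{proof}
Let $F_l$ be the maximizer with $Q_\Lambda F_l=0$. It is odd. Put $\xi^l=(2l+1)^{-1}\sum_{|x|\le l}\theta_{-x}X_xF_l$. At $m_0$ we have
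\[
\|\xi^l\|^2\le\av{\Sigma_l}=\av{J,\xi^l}.
\]
If $I\subset[-j,j]$, the function $(2l+1)^{-1}\sum_{|x|\le l-j}E_I\theta_{-x}F_l$ satisfies \eqref{pot} for $\xi^l$ up to an error $O(l^{-1/2})$. Every weak limit of $\xi^l$ is therefore closed, and $\limsup_l\av{\Sigma_l}\le\|PJ\|^2<\delta^2$. Since $\av{\Sigma_l}_m$ is continuous in $m$, we can fix $l$ so that $\av{\Sigma_l}_m<\delta^2$ near $m_0$.

Taking for $F$ the function $F_\Lambda$ of a closed form gives $\|P_mJ\|_m^2\le2\av{\Sigma_l}_m$. Cutting $[-l',l']$ into intervals of length $2l+1$ and a remainder gives $\av{\Sigma_{l'}}_m\le C\av{\Sigma_l}_m+C(l/l')\|J\|_m^2$.
\end{proof}

\begin{lm}\label{fd}
Let $K\subset\cO$ be compact and $0<\delta<1$. There are $f\in\mathcal C^3$, a triple $J$ of bounded odd local forms with $X_0\cdot J$ bounded, and an integer $l$, such that
\begin{align*}
\|\Xi^f-\Xi(m)\|_m+\|\ba\Xi^f-G\sB(m)-J\|_m&\le C\delta,&&m\in K,\\
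\|\Xi^f\|_m+\|J\|_m+\delta^{-1}\av{\Sigma_l(J)}_m^{1/2}&\le C(1+|m|),&&m\in\cO .
\end{align*}
The constant $C$ depends on $K$ but not on $\delta$.
\end{lm}

\begin{proof}
Let $K'\subset\cO$ be a compact neighbourhood of $K$. By Propositions \ref{closed} and \ref{reg} and Lemma \ref{var}, we can cover $K$ by finitely many open sets $O_i\subset K'$, and choose $m_i\in O_i$ and $f_i\in\mathcal C^3$, so that $J_i=\ba\Xi^{f_i}-G\sB(m_i)$ satisfies
\[
\|P_mJ_i\|_m+|\sB(m)-\sB(m_i)|\le\delta,\qquad m\in O_i .
\]
Each entry $\xi$ of $\Xi^{f_i}-\Xi(m)$ lies in $\gE$, and $\|\xi\|^2=\av{\xi,\ba\xi}$ is the scalar product of $\xi$ with the corresponding entry of $J_i$. So $\|\Xi^{f_i}-\Xi(m)\|_m\le\delta$ on $O_i$.

Take nonnegative $\varrho_i\in C_c^\infty(O_i)$ with $\sum_i\varrho_i\le1$ and with equality on $K$. Put
\[
f=\sum_i\varrho_i(\bar u_{[-r,r]})f_i,\qquad J=\sum_i\varrho_i(\bar u_{[-r,r]})J_i .
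\]
In $Df$, the field $X_0$ acts on a factor $\varrho_i$ for only four translates, and each such term is $O(r^{-1}(1+s_0))$. By \eqref{mom} and Chebyshev's inequality, $\varrho_i(\bar u_{[-r,r]})\to\varrho_i(m)$ in $L^4(\mu_m)$ as $r\to\infty$, uniformly in $m\in\cO$. For large $r$, therefore,
\[
\Big\|Df-\sum_i\varrho_i(m)Df_i\Big\|_m+\Big\|J-\sum_i\varrho_i(m)J_i\Big\|_m\le\delta(1+|m|),\qquad m\in\cO .
\]
This gives all the claims except the one on $\Sigma_l$. On $K'$, that one follows from Lemma \ref{var} and compactness. Off $K'$ it follows from $\av{\Sigma_l}_m\le\|J\|_m^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

Let $K\subset\cO$ be a compact neighbourhood of the range of $U$, and let $e_*=1+\max e(t,y)$. The proof uses two small parameters $\eta,\delta$ and a large one $M$. The constants $C,c$ may depend on $U$, but not on these parameters. The constants $C'$ may depend on everything except $N$.

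Given $\delta$, take $f,J,l$ from Lemma \ref{fd}. Until the last step we replace $U$ by a $C^\infty$ function, denoted by the same letter, that is within $\delta$ of it in $C^{1,2}$ and satisfies \eqref{pde2} up to an error $\delta$. This is possible by Proposition \ref{reg}. We write $\la=\la(U)$ and $\la'=\partial_y\la$. In sums over $x$, macroscopic quantities are evaluated at $(t,x/N)$.

\subsection{The killed process}
By \eqref{init} and the entropy inequality, the total energy is at most $e_*N$ with probability tending to one. We condition on this event and then smooth the density. This changes $\mu^N$ by $o(1)$ in total variation and preserves \eqref{init}. We may thus assume that $\mu^N$ has a Lebesgue density $\rho_0\in C_c^\infty$, supported where
\begin{equation}\label{tot}
\sum_xe_x\le2e_*N .
\end{equation}

Let $n=\lceil\eta N\rceil$. Choose a smooth function $0\le\cV\le N^2$ such that $\cV=0$ if every interval of $n$ sites has energy at most $e_*n$, and $\cV=N^2$ if one of them has energy at least $2e_*n$. Let $\rho_t$ solve
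\[
\partial_t\rho=N^2\mathcal L^*\rho-\cV\rho .
\]
By the Feynman--Kac formula $\rho_t$ is smooth and supported in \eqref{tot}. It is the density of $\omega(N^2t)$ killed at rate $\cV$. We write $\E F=\int F\rho_t$. The mass lost by time $t$ is $\int_0^t\E\cV\,ds$.

\subsection{Entropy production}
Define
\[
\Psi=\sum_x\big(\la\cdot u_x-\mathcal G(\la)\big)+\frac1N\sum_x\la'\cdot\theta_xf,\qquad H(t)=\E[\log\rho_t-\Psi].
\]
The second sum, with its factor $1/N$, is bounded by $C'$, so $H\ge-C'$. Put
\begin{gather*}
\gz_x=NX_x\log\rho,\qquad b_x=\Xi^f_x\la',\\
\cI=\E\sum_x|\gz_x|^2,\qquad\tilde\cI=\E\sum_x|\gz_x-b_x|^2 .
\end{gather*}
By \eqref{div},
\[
\dot H=-\cI+\E\sum_x\gz_x\cdot\ba_x^*NX_x\Psi-\E\,\partial_t\Psi-\E\big[\cV(\log\rho-\Psi+1)\big].
\]
This is understood in integrated form, and is justified by replacing $\log\rho$ with $\log(\rho+\eps)$ and letting $\eps\to0$.

Under the density $e^\Psi$, the set $\{\cV>0\}$ has mass at most $e^{-2c_\eta N}$ for large $N$, with $c_\eta>0$ independent of $\delta$. We use $-\rho\log(\rho/\psi)\le\psi$ with $\psi=e^{\Psi+c_\eta N}$. It shows that the last term of $\dot H$ is at most $1-c_\eta N\,\E\cV$.

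Next, $|NX_x\Psi-b_x|\le C'N^{-1}(1+s_x)$, and $\ba_x^*$ preserves a bound of this kind. By \eqref{tot} this error contributes at most $C'\sqrt\cI$. Since $\ba_x^*=2-\ba_x$, we obtain
\begin{equation}\label{H1}
\begin{split}
\dot H+c_\eta N\E\cV\le{}&-\tilde\cI+C'(1+\sqrt\cI)\\
&+\E\sum_x\big[|b_x|^2-\gz_x\cdot\ba_xb_x-\partial_t\la\cdot(u_x-U)\big].
\end{split}
\end{equation}

Define the triple $R=R_{t,y}$ by $\ba\Xi^f=G\sB(U)+R+J$. This splits $\gz_x\cdot\ba_xb_x$ into three terms. For the first, \eqref{G} and a summation by parts give
\[
-\E\sum_x\gz_x\cdot G_x\sB(U)\la'=\E\sum_xu_x\cdot\partial_y\big(\sB(U)\la'\big)+o(N).
\]
For the second,
\[
-\gz_x\cdot R_x\la'\le\tfrac14|\gz_x-b_x|^2+|R_x\la'|^2-b_x\cdot R_x\la' .
\]
The third contributes $N\E\sum_x\la'\cdot\theta_x(X_0\cdot J)$. Up to $C'$, this equals $\frac N{2l+1}\E\sum_x\la'\cdot\theta_x\Upsilon$, where $\Upsilon=\sum_{|z|\le l}X_z\cdot J_z$. The function $\Upsilon$ is bounded and has mean zero on each fibre of $\Lambda$. On such a fibre, write $F=\av F+(F-\av F)$. The definition of $\Sigma_l$ and Proposition \ref{gap}(i) give
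\[
|\av{\Upsilon F^2}|\le C\|F\|\big((2l+1)\Sigma_l\,\cD_\Lambda(F)\big)^{1/2}+C'\cD_\Lambda(F).
\]
We apply this to $F=\sqrt\rho$ on all translates of $\Lambda$, and use $|\Lambda|\le2(2l+1)$. The third contribution is then at most
\[
\delta\cI+C\delta^{-1}\E\sum_x\theta_x\Sigma_l+C'(1+\cI/N).
\]

Introduce the local functions $h_M=|\Xi^f|\,s_0\one_{s_0>M}$ and
\[
\Theta=(1+6\delta)|\Xi^f\la'|^2-\Xi^f\la'\cdot R\la'+|R\la'|^2+C\delta^{-1}\Sigma_l+h_M .
\]
We have $3\delta\cI\le6\delta\tilde\cI+6\delta\,\E\sum_x|b_x|^2$. So for small $\delta$ and large $N$, \eqref{H1} becomes
\begin{equation}\label{H2}
\begin{split}
\dot H+c_\eta N\E\cV\le{}&-\tfrac12\tilde\cI-\delta\cI-\E\sum_x\theta_xh_M+o(N)\\
&+\E\sum_x\big[\theta_x\Theta+u_x\cdot\partial_y(\sB(U)\la')-\partial_t\la\cdot(u_x-U)\big].
\end{split}
\end{equation}

\subsection{Local equilibrium}
Let $\mathcal S_M=\E\sum_xs_x^2\one_{s_x>M}$. We have $|Df|+|\ba Df|\le C'\sqrt{1+s_0}$, and $J$ and $\Sigma_l$ are bounded. Hence $|\Theta|\le Cs_0^2+C'$. For a large enough $M'\ge M$, the bounded function $\Theta'=\Theta\one_{s_0\le M'}$ therefore satisfies $|\Theta-\Theta'|\le Cs_0^2\one_{s_0>M}$.

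Let $m_x=\bar u_{[x-r,x+r]}$. By Proposition \ref{gap}(i), replacing each $\theta_x\Theta'$ in \eqref{H2} by its average over the fibre of $[x-r,x+r]$ costs at most $C'(\cI/N)^{1/2}\le\delta\cI+C'$. By Proposition \ref{gap}(ii) we can fix $r\ge M/\delta$ so that this average is within $\delta$ of $\av{\Theta'}_{m_x}$. In the linear terms of \eqref{H2} we replace $u_x$ by $m_x$, at a cost $o(N)$.

For $m\in K$, Lemma \ref{fd} shows that $\Xi^f$ and $R$ are within $C\delta$ of $\Xi(m)$ and $G(\sB(m)-\sB(U))$. We use \eqref{G}, \eqref{M} and the Lipschitz continuity of $\sB$ on $K$. The terms containing $\sM(m)$ cancel, and we get
\[
\av{\Theta'}_m\le\la'\cdot\chi(m)\sB(U)\la'+C\big(\delta+e^{-cM}+|m-U|^2\big).
\]
Consider the function
\[
\Omega(m)=\la'\cdot\chi(m)\sB(U)\la'+m\cdot\partial_y(\sB(U)\la')-\partial_t\la\cdot(m-U).
\]
Its value at $m=U$ is $\partial_y(U\cdot\sB(U)\la')$, whose sum over $x$ is $o(N)$. By the symmetry of $\nabla^3\mathcal G$, its gradient in the variable $\la(m)$ at $m=U$ is
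\[
\partial_y\big(\chi(U)\sB(U)\la'\big)-\partial_tU=O(\delta).
\]
Thus $\Omega(m)\le\Omega(U)+C(\delta+|m-U|^2)$ on $K$. For $m\notin K$, Lemma \ref{fd} and \eqref{mom} bound $\av{\Theta'}_m$ and the linear terms by $C(1+|m|)^2\le C|m-U|^2$. So the second line of \eqref{H2} is at most
\[
\delta\cI+C\mathcal S_M+C\,\E\sum_x|m_x-U|^2+C(\delta+e^{-cM})N+o(N).
\]

Let $d_x=\min(|m_x-U|,|m_x-U|^2)$. Distinguishing whether or not the energy component of $m_x$ exceeds $2M$, we find
\[
\E\sum_x|m_x-U|^2\le CM\,\E\sum_xd_x+C\mathcal S_M .
\]
By Bernstein's inequality, $e^{crd_x}$ has expectation at most $C$ under $\mu^N_{U(t,\cdot)}$ for large $N$. The entropy inequality, with H\"older's inequality over families of disjoint blocks, gives $\E\sum_xd_x\le C(H+C'+N/r)$. Altogether,
\begin{equation}\label{H3}
\begin{split}
\dot H+c_\eta N\E\cV\le{}&-\tfrac12\tilde\cI-\E\sum_x\theta_xh_M+C\mathcal S_M\\
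&+CM(H+C')+C(\delta+e^{-cM})N+o(N).
\end{split}
\end{equation}

\subsection{Removal of the large energies}
Apply \eqref{pointwise} to an interval $I$ of $n$ sites, and multiply it by $\one\{\cH_I\le2e_*n\}$. This factor commutes with the fields $Z_x$ of $I$, and it equals $1$ unless $\cV=N^2$. Sum over all translates of $I$, divide by $n$, and integrate by parts against $\rho$. The result is
\[
\mathcal S_M\le CM\,\E\sum_xe_x\one_{e_x>M/3}+C\eta\,\E\sum_x|\gz_x|\,s_x\one_{s_x>M}+C\,\E\cV .
\]
By the entropy inequality the first expectation is at most $C(H+C'+Ne^{-cM})$. In the second we use $|\gz_x|\le|\gz_x-b_x|+C|\Xi^f_x|$. Thus
\[
\mathcal S_M\le CM(H+C'+Ne^{-cM})+C\eta\Big(\tilde\cI+\mathcal S_M+\E\sum_x\theta_xh_M\Big)+C\,\E\cV .
\]
We now fix $\eta$, independently of $\delta$ and $M$, so small that the terms with a factor $\eta$ are absorbed, here and in \eqref{H3}. For large $N$ we arrive at
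\begin{equation}\label{H4}
\dot H+\tfrac12c_\eta N\E\cV\le CM(H+C')+C(\delta+e^{-cM})N+o(N).
\end{equation}

\subsection*{The end of the proof of Theorem \ref{main}}
We return to the true solution $U$. Let $\mathfrak h(t)$ be the upper limit of $N^{-1}\E\log(\rho_t/\psi_t)$, where $\psi_t$ is the density of $\mu^N_{U(t,\cdot)}$. It is nonnegative. By \eqref{tot} it differs from the upper limit of $H(t)/N$ by at most $C\delta$. Note that $\rho_t$ does not depend on $\delta$ or $M$. If $\mathfrak h(t_1)=0$, then \eqref{H4} and Gronwall's lemma give
\[
\mathfrak h(t)+c_\eta\limsup_N\int_{t_1}^t\E\cV\,ds\le C(\delta+e^{-cM})\,e^{CM(t-t_1)} .
\]
Let $\delta\to0$ and then $M\to\infty$, as in Yudovich's uniqueness argument for the Euler equations. The left side vanishes for $t-t_1\le c/(2C)$. Since $\mathfrak h(0)=0$, finitely many such steps show that $\mathfrak h=0$ on $[0,t_0]$ and that the killed mass tends to zero.

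By the entropy inequality, an event that is exponentially unlikely under $\mu^N_{U(t,\cdot)}$ then has vanishing mass under $\rho_t$, and hence under the law of $\omega(N^2t)$. A deviation from the limit in Theorem \ref{main} is such an event, because $h$ is local and has a finite exponential moment. \qed

\section{Proof of Proposition \ref{gap}}\label{s7}

The substitution $\omega_x=(k_*,p_*)+a\omega_x'$ transforms the fibres and the fields $Y_x,Z_x$ into those associated with the potential
\[
\tilde V(k)=a^{-2}\big[V(k_*+ak)-V(k_*)-V'(k_*)ak\big].
\]
This potential satisfies \eqref{V} with the same constants, and $\tilde V(0)=\tilde V'(0)=0$. The class of such potentials is relatively compact in $C^1_{\rm loc}$. We may therefore normalize the parameters, as long as the estimates are uniform over the class.

\subsection{Proof of (ii)}
Normalize so that $\la=(0,0,-1)$. By compactness $\chi$ is uniformly nondegenerate, and $u_0$ has a uniform exponential moment. The characteristic function of $u_0$ at $\xi\in\R^3$ is a product of two integrals. The one in $p$ has modulus
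\[
(1+\xi_3^2)^{-1/4}\exp\{-\xi_2^2/(2+2\xi_3^2)\}.
\]
The one in $k$ is at most $C(1+|\xi_3|)/|\xi_1|$, by an integration by parts. So the product is $O(|\xi|^{-1/2})$. By compactness, its modulus is also uniformly less than $1$ outside any neighbourhood of the origin.

Let $g_n$ be the density of $n^{-1/2}\sum_{x\le n}\tilde u_x$. Fourier inversion, as in the usual proof of the local limit theorem, shows that for large $n$ it is within $Cn^{-1/2}$ of the standard Gaussian density in $C^2(\R^3)$. The density in (ii) is proportional to
\begin{equation}\label{marg}
g_{n-j}\big(-(n-j)^{-1/2}(\tilde u_1+\dots+\tilde u_j)\big).
\end{equation}
Since $\nabla g_{n-j}(0)=O(n^{-1/2})$, Taylor's formula proves (ii).

\subsection{Proof of (iii)}
Let $\|h\|_m=1$. For $m'$ near $m$, an expansion of the one-site density $d\mu_{m'}/d\mu_m$ in $L^2(\mu_m)$ gives $\av h_{m'}=O(|m'-m|^2)$. By (ii),
\[
|Q_Ih|\le C(|\bar u_I-m|^2+n^{-1})\quad\text{on }\{|\bar u_I-m|\le c\}.
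\]
The right side has norm $O(1/n)$.

For the complement, let $A=\{e_1>\sqrt n(1+\cH_I/n)\}$. By (ii) and \eqref{mom} we have $Q_I\one_A\le Ce^{-c\sqrt n}$, so $\|Q_I(h\one_A)\|\le Ce^{-c\sqrt n}$. On $A^c\cap\{|\bar u_I-m|>c\}$ we have $|\bar u_{[2,n]}-m|>c/2$ for large $n$. The latter event is independent of $h$ and exponentially unlikely. This proves (iii).

\subsection{Proof of (i) for fixed $n$}
Normalize the fibre so that $\sum k_x=\sum p_x=0$ and $\cH_I=1$. Given $k$, the momenta are uniformly distributed on a sphere. Let $\Pi$ be the average over this sphere. The fields $Y_2,\dots,Y_{n-1}$ generate the Lie algebra of its rotations. This follows by induction, since $\mathfrak{so}(j)$ is a maximal subalgebra of $\mathfrak{so}(j+1)$. By H\"ormander's subelliptic estimate \cite{H}, the operator $\sum Y_x^2$ has compact resolvent on the sphere, and its kernel consists of the constants. Its gap does not depend on the radius. Together with \eqref{K}, this gives
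\begin{equation}\label{proj}
\|(1-\Pi)F\|^2+\sum_x\|(1-Q_x)F\|^2\le C_n\cD_I(F).
\end{equation}

We claim that the Markov kernel $\cP=\Pi Q_1\Pi Q_2\cdots\Pi Q_{n-1}\Pi$ satisfies Doeblin's condition, uniformly in the potential. An orbit of $Z_x$ passes through $k_x=k_{x+1}$ and has bounded speed. So with probability at least $c\eps$ the step $Q_x$ replaces $k_x$ and $k_{x+1}$ by their mean, up to an error $\eps$. A sweep of exact averagings is a strict contraction on $\{\sum k_x=0\}$. Hence a power of $\cP$ brings $k$ into any given neighbourhood of $0$, with probability bounded below.

When $k$ is small, after the step $\Pi$ we have $|w_x|\ge c_n$ with probability at least $c_n$. The step $Q_x$ then moves $k$ in the direction $\partial^k_x$, by an amount whose density is bounded below on a fixed interval around $0$. These $n-1$ directions are independent. After one more sweep, the law of $k$ therefore dominates a multiple of the Lebesgue measure on a fixed ball, and $p$ is uniform given $k$. This proves the claim.

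It follows that $\cP^i-Q_I$ has norm at most $1/8$ on $L^\infty$, for some $i=i(n)$. Its norm on $L^1$ is at most $2$, so its norm on $L^2$ is at most $1/2$. Thus $\operatorname{Var}(F)\le4\|F-\cP^iF\|^2$. By telescoping and \eqref{proj}, this is at most $C_n\cD_I(F)$.

\subsection{Proof of (i) for large $n$}
Normalize again so that $\la=(0,0,-1)$. Let $\Gamma h(\omega_1)=\av{h(\omega_2)\,|\,\omega_1}$, acting on one-site functions with mean zero on the fibre. We claim that
\begin{equation}\label{pair}
-Cn^{-1}\le\Gamma\le Cn^{-4/3}.
\end{equation}
Let $A=\{|\tilde u|>n^{1/20}\}$. Given $\omega_1$, the other sites have a microcanonical law with bounded energy per site. By (ii) and \eqref{mom}, the conditional probability that $\omega_2\in A$ is at most $C\exp(-cn^{1/20})$, whatever $\omega_1$ is. By the Cauchy--Schwarz inequality we can thus restrict $\av{h(\omega_1)h(\omega_2)}$ to $\omega_1,\omega_2\notin A$.

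Near the origin $\nabla^2\log g_{n-2}=-\mathrm{Id}+O(n^{-1/2})$. By \eqref{marg}, the density of $(\omega_1,\omega_2)$ on $A^c\times A^c$ is therefore
\[
\alpha(\omega_1)\alpha(\omega_2)\big[1-n^{-1}\tilde u_1\cdot\tilde u_2+O(n^{-4/3})\big],\qquad\alpha=1+O(n^{-9/10}).
\]
If $h$ has mean zero and norm one, (ii) gives $\int_{A^c}h\alpha\,d\mu_m=O(n^{-9/10})$. So the first term in the bracket contributes $O(n^{-9/5})$. The second contributes a number in $[-C/n,0]$. This proves \eqref{pair}.

For one-site functions $h_x$ with mean zero, and $h=\sum_xh_x$, we now have
\begin{align*}
\operatorname{Var}\Big(\sum_xh_x(\omega_x)\Big)&=\sum_x\av{h_x,(1-\Gamma)h_x}+\av{h,\Gamma h}\\
&\le(1+Cn^{-1/3})\sum_x\|h_x\|^2 .
\end{align*}
By duality, $\sum_x\operatorname{Var}\av{F|\omega_x}\le(1+Cn^{-1/3})\operatorname{Var}F$. Equivalently,
\[
\frac1n\sum_x\|(1-Q_{I\setminus\{x\}})F\|^2\ge\Big(1-\frac1n-\frac C{n^{4/3}}\Big)\operatorname{Var}F .
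\]
This holds on every fibre, so we can iterate it down to a fixed large $n_0$. We find that $\operatorname{Var}F$ is at most $Cn$ times the average of $\|(1-Q_B)F\|^2$ over the subsets $B\subset I$ with $n_0$ sites. At most $n_0$ transpositions turn $B$ into an interval. So \eqref{move} and the estimate for fixed size give $\|(1-Q_B)F\|^2\le Cn\cD_I(F)$. \qed

\section{Proof of Proposition \ref{closed}}\label{s8}

In this section and the next, $m$ lies in a compact set $K\subset\cO$, and the constants may depend on $K$. Fix $A_0$ so that
\begin{equation}\label{A0}
\mu_m\{\cH_{[1,10^4L]}>A_0L\}\le e^{-L},\qquad m\in K,\quad L\ge1 .
\end{equation}

\subsection{Localization of a stationary potential}
A \emph{stationary potential} of an odd form $\xi$ is a family of mean zero functions $F_I$, indexed by intervals, that satisfy \eqref{pot} and
\[
E_IF_{I'}=F_I\ \ (I\subset I'),\qquad F_{I+1}=\theta_1F_I,\qquad F_{-I}=-F_I\circ\mathcal R .
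\]
Such an $F_I$ has mean zero on every fibre of $I$. By Proposition \ref{gap}(i),
\begin{equation}\label{size}
\|F_I\|\le C|I|^{3/2}\|\xi\| .
\end{equation}

Fix a smooth function $0\le\varphi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\Phi_L$ multiply the component of a form on $B$ by $\varphi(d/L)$, where $d$ is the number of sites in the smallest interval that contains $B$ and $[-1,1]$. This operator is symmetric and commutes with $\ba$. Put
\[
\mathrm t_L(\xi)=\big\|\xi\,\one\{\cH_{[-2L,2L]}>A_0L\}\big\| .
\]

\begin{lm}\label{cut}
Let $L$ be large, and let $\xi$ have a stationary potential on the intervals of length at most $5L$. There is a function $f$ of at most $2L+8$ consecutive sites, with $f,X_xf\in L^2$ and $Df\in\gE$, such that $\|Df\|\le C\|\xi\|$ and
\begin{align}
\|Df-\Phi_L\xi\|&\le C\big(L^{-3/2}\|F_{[1,5L]}\|+L^{-1/2}\|\xi\|+\mathrm t_L(\xi)\big),\label{c1}\\
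|\av{Df-\xi,J}|&\le C\|\xi\|\big(L^{-1/2}\|J\|+\mathrm t_L(J)\big),\label{c2}\\
\big\|Df\,\one\{\cH_{[-n,n]}>A_0n\}\big\|&\le Ce^{-cn}\|\xi\|,\qquad n\ge6L.\label{c3}
\end{align}
In \eqref{c2}, $J$ is any form that depends on the sites of $[-L/4,L/4]$.
\end{lm}

\begin{proof}
Let
\[
c_n=\varphi\Big(\frac nL\Big)-2\varphi\Big(\frac{n+1}L\Big)+\varphi\Big(\frac{n+2}L\Big).
\]
Then $|c_n|\le CL^{-2}$, $c_n=0$ unless $L-1\le n<2L$, and
\begin{equation}\label{cn}
\sum_nc_n=0,\qquad\Phi_L=\sum_{I\supset[-1,1]}c_{|I|}E_I .
\end{equation}
The noise degenerates where some $w_x$ vanishes. To avoid these places we use the weight
\[
\varpi_j^+=w_j^2w_{j+1}^2\big/E_{\le j}[w_j^2w_{j+1}^2]
\]
and its mirror image $\varpi^-_i$. Here $E_{\le j}=E_{(-\infty,j]}$, and the denominator is a quadratic polynomial comparable to $1+p_j^2$. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For $I=[i,j]$ put
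\[
\phi_I=E_I\big[\varpi_i^-\varpi_j^+F_{[i-2,j+2]}\big],\qquad\zeta_I=\zeta\big(\cH_{[i-4,j+4]}/(A_0L)\big),
\]
and let $f=\sum_nc_n\zeta_{[1,n]}\phi_{[1,n]}$. Then $Df=\sum_Ic_{|I|}X_0(\zeta_I\phi_I)$ is odd. It contains three kinds of terms.

\emph{Derivatives of the cutoff.} We have $X_0\zeta_I\ne0$ for only $O(L)$ intervals. For these, $|X_0\zeta_I|\le Cs_0/L$ and $s_0$ is independent of $\phi_I$. By \eqref{size} the sum of these terms has norm at most $CL^{-1/2}\|\xi\|$.

\emph{Interior terms.} If $i\le-2$ and $j\ge2$, then $X_0\phi_I=E_I[\varpi_i^-\varpi_j^+\xi]$. Since $E_{\le j}\varpi_j^+=1$, its distance from $E_I\xi$ is at most $C\|(E_{\le j+2}-E_{\le j})\xi\|$ plus the analogous term at $i$. The squares of these increments sum to at most $2\|\xi\|^2$. Up to an error of norm $CL^{-1/2}\|\xi\|$, the interior terms therefore add up to
\begin{equation}\label{int}
\Phi_L\xi-\sum_{I\supset[-1,1]}c_{|I|}(1-\zeta_I)E_I\xi .
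\end{equation}
By \eqref{A0}, $\|(1-\zeta_I)E_I\xi\|\le\mathrm t_L(\xi)+e^{-L/2}\|\xi\|$.

\emph{Boundary terms.} By symmetry we may take $j\in\{-1,0,1\}$. For a function $F$ of the sites $x\le j+2$, write $\mathcal TF=E_{\le j}[\varpi_j^+F]$ and $\hat F=F-E_{\le j}F$. Say that a coefficient has \emph{order $d$} if it is bounded by $(1+s_{j-1})^{d/2}$ times a polynomial in the actual and the integrated values of $\omega_{j+1},\omega_{j+2}$. We claim that each entry of $X_0\mathcal TF$ can be written as
\begin{equation}\label{bd}
E_{\le j}\Big[\alpha\hat F+\sum_{|z-j|\le1}\beta_z\cdot X_zF\Big],
\end{equation}
with $\alpha,\beta_z$ of order $1$.

Only the derivatives in the sites $x\le j$ act on $\mathcal TF$. When they fall on $\varpi_j^+$ they give a term $\alpha F$. When they fall on $F$, their coefficients are evaluated at the actual values of $\omega_{j+1},\omega_{j+2}$ rather than the integrated ones. We therefore get $X_0F$, plus derivatives in the integrated variables with coefficients of order $1$, plus a combination of $\partial_{k_j}F$, $\partial_{p_j}F$ and $\partial_{p_{j-1}}F$ with coefficients of order $0$. Modulo derivatives in the integrated variables, the last three are combinations of $\partial^k_jF$, $\partial^p_jF$ and $\partial^p_{j-1}F$. Now use
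\begin{gather*}
w_j\partial^k_j=Z_j+v_j\partial^p_j,\qquad w_j\partial^p_{j-1}=Y_j+w_{j-1}\partial^p_j,\\
w_{j+1}\partial^p_j=Y_{j+1}+w_j\partial^p_{j+1}.
\end{gather*}
The weight $\varpi^+_j$ cancels the divisions by $w_j$ and $w_{j+1}$, and leaves coefficients of order $1$. Integrating by parts in $\omega_{j+1},\omega_{j+2}$, we obtain \eqref{bd} with $F$ in place of $\hat F$. The case $F=1$ shows that $E_{\le j}\alpha=0$, which proves the claim.

Let $B=[-L/4,j]$ and $A=\{\cH_B\le3A_0L\}$. We apply \eqref{weight} on $B$ to the first term of \eqref{bd}, and the bound $s_{j-1}\le CL$ to the others. This gives
\begin{equation}\label{N}
\begin{gathered}
\|\one_AX_0\mathcal TF\|^2\le C\mathcal N(F),\\
\mathcal N(F):=\|\hat F\|^2+L\,\cD_B(\hat F)+L\sum_{|z-j|\le1}\|X_zF\|^2 .
\end{gathered}
\end{equation}
It holds for smooth $F$ and extends by density. In particular $X_xf\in L^2$ for all $x$, so that $Df\in\gE$.

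Let $F^\circ=F_{[-2L-3,j+2]}$. By stationarity the numbers $\|F_{[1,n+2]}-F_{[1,n]}\|^2$ are nondecreasing in $n$. Their sum over $n\le5L-2$ is at most $2\|F_{[1,5L]}\|^2$. Also, $\cD_B(\hat F^\circ)\le\sum_n\|(E_{\le n+2}-E_{\le n})\xi\|^2\le2\|\xi\|^2$. Hence
\begin{equation}\label{N0}
\mathcal N(F^\circ)\le C\big(L^{-1}\|F_{[1,5L]}\|^2+L\|\xi\|^2\big)\le CL^2\|\xi\|^2 .
\end{equation}
Now $\phi_I=\mathcal TF$ with $F=E_{\ge i}[\varpi_i^-F^\circ]$. The map $F^\circ\mapsto F$ is bounded on $L^2$ and acts only on sites to the left of $B$, so $\mathcal N(F)\le C\mathcal N(F^\circ)$. Since $\zeta_I\le\one_A$ and $\sum_n|c_n|\le C/L$, the boundary terms have total norm at most $CL^{-1}\mathcal N(F^\circ)^{1/2}$. This proves \eqref{c1}. With \eqref{size}, it also proves $\|Df\|\le C\|\xi\|$.

\emph{Proof of \eqref{c2}.} By the last bound we may assume that $J$ vanishes where $\cH_{[-L/4,L/4]}>A_0L$. Then $J$ is supported in $A$, and $\|(1-\zeta_I)J\|\le e^{-L/2}\|J\|$. So in the scalar product with $J$ we can replace $\zeta_I$ by $1$, both in \eqref{int} and in the boundary terms. Moreover $\Phi_LJ=J$. For fixed $j$, the boundary terms then contribute $\av{X_0\mathcal TF,J}$, where
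\[
F=E_{\ge-L/4}[\bar\varpi F^\circ],\qquad\bar\varpi=\sum_ic_{j-i+1}\varpi_i^- .
\]
By \eqref{cn}, $\bar\varpi$ has mean zero, and therefore $\|\bar\varpi\|^2\le CL^{-3}$. It depends only on the sites that are integrated out. Thus $\mathcal N(F)\le CL^{-3}\mathcal N(F^\circ)\le CL^{-1}\|\xi\|^2$, and \eqref{N} gives \eqref{c2}.

\emph{Proof of \eqref{c3}.} On the support of $X_0(\zeta_I\phi_I)$, the event in \eqref{c3} forces the sites of $[-n,n]$ outside $[i-4,j+4]$ to carry an energy of at least $A_0n/2$. This has probability at most $Ce^{-cn}$, and is independent of $\zeta_IX_0\phi_I$ and of $\phi_I$. The polynomial bounds above finish the proof.
\end{proof}

\subsection*{The end of the proof of Proposition \ref{closed}}
Let $\xi$ be closed and odd. For a symmetric interval $I$, choose $F_I$ in \eqref{pot} with $Q_IF_I=0$. This function is unique, hence odd, and it satisfies \eqref{size}. By oddness and uniqueness, $E_IF_{I'}=F_I$ for symmetric $I\subset I'$. We use this relation to define $F_I$ for all intervals.

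Put $F_I'=\theta_1F_{I-1}-F_I$. Then $X_xF'_I=0$ for $x\in I^\circ$, so $F_I'$ is a function of $\bar u_I$. The family $F'_I$ is thus consistent and invariant under permutations of the sites. Its component on a set of $d$ sites is a function $g_d$ that depends only on $d$. In particular the family is translation covariant, and $\theta_nF_{I-n}-F_I=nF'_I$. For $I=[1,n]$, \eqref{size} gives
\[
\sum_d\binom nd\|g_d\|^2=\|F'_I\|^2\le Cn .
\]
So $g_d=0$ for $d\ge2$, and $\sum_{x\in I}g_1(\omega_x)$ is a function of $\bar u_I$. Let $h$ be the part of $g_1$ orthogonal to $u$. Then $\sqrt n\|h\|=n\|Q_Ih\|\le C\|h\|$ by Proposition \ref{gap}(iii), so $h=0$. Hence $g_1=-b\cdot(u-m)$ for some $b\in\R^3$.

It follows that $F_I-\sum_{x\in I}x\,b\cdot(u_x-m)$ is a stationary potential of $\xi-\Xi^0b$. Lemma \ref{cut} gives a bounded sequence in $\gE$, which by \eqref{c2} converges weakly to $\xi-\Xi^0b$ as $L\to\infty$. Thus $\xi-\Xi^0b\in\gE$. Finally, $\ba\Xi-G\sB$ is orthogonal to $\gE$ and to $\Xi^0$, by \eqref{G} and \eqref{M}. \qed

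\section{Proof of Proposition \ref{reg}}\label{s9}

We fix one entry of the corrector and drop its index. Everything below also holds with $\ba$ and $\ba^*$ exchanged.

\subsection{Periodic correctors}
On each fibre of $\T_L$, the Lax--Milgram lemma gives a unique $W_L$ with mean zero such that
\[
\sum_x\av{X_xF,\ba_x(\Xi^0_x+X_xW_L)}=0\quad\text{for all }F .
\]
It is odd and translation invariant, and it does not depend on $m$. Let $\Xi^L=\Xi^0+X_0W_L$. Then $\ba\Xi^L\perp X_0F$ for every translation invariant $F$. By Proposition \ref{gap}(ii) and \eqref{mom},
\begin{equation}\label{per}
Q_{\T_L}|\Xi^L|^2\le C(1+\cH_{\T_L}/L)^2 .
\end{equation}

Call an odd function $f$ \emph{$l$-local} if it is a finite sum of functions of at most $l/2$ consecutive sites, each in $L^2$ together with its derivatives $X_x$, and if
\begin{equation}\label{loc}
\big\|\Xi^f\one\{\cH_{[-n,n]}>A_0n\}\big\|\le l/n^2,\qquad n\ge l .
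\end{equation}
The function $f=0$ is $l$-local for large $l$. Below, $\|\Xi^f\|$ is always bounded by a constant depending only on $K$. The form $\Xi^f$ depends on the sites of $[-l,l]$, so \eqref{A0} and \eqref{loc} give $\mathrm t_n(\Xi^f)\le C/l$ for $n\ge4l$.

\begin{lm}\label{transfer}
Let $f$ be $l$-local and $L\ge100l$. For every odd translation invariant function $F$ on $\T_L$,
\begin{equation}\label{T1}
|\av{X_0F,\ba(\Xi^L-\Xi^f)}|\le C\big(\|\Xi-\Xi^f\|+l^{-1/2}\big)\|E_{[-20l,20l]}X_0F\| .
\end{equation}
Moreover, the numbers $\|\Xi^L-\Xi^f\|+l^{-1/2}$ and $\|\Xi-\Xi^f\|+l^{-1/2}$ are comparable.
\end{lm}

\begin{proof}
The functions $E_IF$, $|I|\le20l$, are a stationary potential of $\xi=E_{[-20l,20l]}X_0F$. Let $g$ be the function given by Lemma \ref{cut} at scale $4l$. The left side of \eqref{T1} equals $|\av{\xi,\ba\Xi^f}|$. By \eqref{c2} it is within $Cl^{-1/2}\|\xi\|$ of
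\[
|\av{Dg,\ba\Xi^f}|=|\av{Dg,\ba(\Xi^f-\Xi)}|\le C\|\xi\|\,\|\Xi^f-\Xi\| .
\]
This proves \eqref{T1}. The choice $F=W_L-\sum_x\theta_xf$ gives one of the two comparisons. For the other, apply the same argument to $\xi\in D\mathcal C$ and use $\av{Dg,\ba\Xi^L}=0$. Then let $\xi$ tend to $\Xi-\Xi^f$.
\end{proof}

\subsection{Improvement of a local approximation}
Let $C_0=2+\sup_{m\in K}\|\Xi-\Xi^0\|_m$.

\begin{lm}\label{improve}
There are integers $R\ge2$ and $l_0$ with the following property. Let $m\in K$ and $l\ge l_0$, and let $f$ be $l$-local with
\[
r:=\|\Xi-\Xi^f\|+l^{-1/3}\le C_0 .
\]
Then some $Rl$-local $f'$ satisfies $\|\Xi-\Xi^{f'}\|\le\frac12R^{-1/3}r$.
\end{lm}

\begin{proof}
Let $R\ge192$ be a multiple of $48$, and let $L=100Rl$. The constants $C$ will not depend on $R$. Consider any sequence of data with $l\to\infty$, whose parameters converge to some $m_\infty\in K$. We construct $f'$ such that, along a subsequence,
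\begin{equation}\label{goal}
\|\Xi-\Xi^{f'}\|\le(CR^{-3/8}+o(1))\,r .
\end{equation}
For $R$ large this proves the lemma, by contradiction. Note that $l^{-1/2}=o(r)$.

On $\T_L$ put
\[
W=W_L-\sum_x\theta_xf,\qquad\xi=X_0W=\Xi^L-\Xi^f,\qquad\bar W=L^{-3/2}r^{-1}W .
\]
By Lemma \ref{transfer} and Proposition \ref{gap}(i),
\begin{equation}\label{apr}
\|\xi\|\le Cr,\qquad\sum_x\|X_x\bar W\|^2\le CL^{-2},\qquad\|\bar W\|\le C .
\end{equation}
Let $I=[1,L/2]$ and $F=E_I\bar W$. The first two steps show that
\begin{equation}\label{small}
\|F\|\le CR^{-1/2}+o(1).
\end{equation}
After a linear change of the conserved quantities we may assume that $\chi(m_\infty)=\mathrm{Id}$. Let $(\varphi_j)$ be the real trigonometric basis of $L^2(\T)$, with $-\varphi_j''=\alpha_j\varphi_j$. The vectors
\[
\eta_j=L^{-1/2}\sum_x\varphi_j(x/L)(u_x-m)
\]
converge, with all their moments, to independent standard Gaussian vectors.

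\emph{Step 1: $F$ is close to a polynomial in $\eta$.}
Let $E^B$ denote integration over the sites of $B$. For $x\in I$ and $y=x+L/2$,
\[
\|(1-E^{\{x\}})F\|\le\|\bar W-\bar W^{xy}\|+\|(1-E^{\{y\}})E_{I\cup\{y\}}\bar W\| .
\]
The functions in the last norm are orthogonal for different $y$. So \eqref{move} and \eqref{apr} give
\begin{equation}\label{deg}
\sum_{x\in I}\|(1-E^{\{x\}})F\|^2\le C .
\end{equation}
The components of $F$ on more than $d$ sites thus have total squared norm at most $C/d$.

Divide $I$ into $a$ long intervals of nearly equal length. By Proposition \ref{gap}(i) and \eqref{apr}, symmetrizing $F$ within each of them changes it by at most $C/a$ in norm.

Divide $I$ also into short blocks, of lengths between $b$ and $2b$. In the symmetrized function, the components on at most $d$ sites that have two sites in one short block have total norm $o(1)$. Let $\pi_x$ be the projection, in the variable $\omega_x$, onto the orthogonal complement of $1$ and $u_x$. If $B$ is the short block of $x$, then Proposition \ref{gap}(iii) and duality give
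\[
\|\pi_xE^{B\setminus\{x\}}F\|\le\|(1-Q_B)F\|+Cb^{-1}\|(1-E^B)F\| .
\]
By \eqref{apr} and \eqref{deg}, the sum over $x$ of the squares is at most $Cb^3L^{-2}+C/b$.

Consider the space of functions that are symmetric within the long intervals and multilinear, of degree at most $d$, in the vectors $u_x-m$. We have shown that, for $a,b,d$ large, $F$ is eventually as close as we wish to this space. Its dimension does not depend on $L$. Its normalized basis elements are asymptotic in $L^2$ to Hermite polynomials in the normalized sums of $u_x-m$ over the long intervals. These sums are in turn approximated by finite combinations of the $\eta_j$. We pass to a diagonal subsequence. Then for every $\eps>0$ there is a fixed polynomial $\cQ$, in finitely many $\eta_j$, such that $\limsup\|F-\cQ(\eta)\|\le\eps$.

\emph{Step 2: testing $\bar W$ against a polynomial.}
We have $\|F\|^2=\av{\bar W,F}$. So \eqref{small} follows from Step 1 once we prove, for every fixed polynomial $\cQ$, that
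\begin{equation}\label{test}
\limsup|\av{\bar W,\cQ(\eta)}|\le CR^{-1/2}\|\cQ\| .
\end{equation}
Here $\|\cQ\|$ is the Gaussian $L^2$ norm. By the symmetries of $\bar W$ we may assume that $\cQ$ is odd and translation invariant.

Let $\sM=\sM(m_\infty)$, and consider the Ornstein--Uhlenbeck operator
\[
\mathcal A=\sum_j\alpha_j(\eta_j-\nabla_j)\cdot\sM^T\nabla_j .
\]
Identify the $n$-th Wiener chaos isometrically with the symmetric kernels in $L^2(\T^n;(\R^3)^{\otimes n})$. On these, $\mathcal A$ acts as $-\sum_i\sM^T_{(i)}\partial_i^2$, where $\sM^T_{(i)}$ acts on the $i$-th factor. Its symbol at the frequency $q\in\mathbb Z^n$ has symmetric part at least $c|q|^2$, with $c$ independent of $n$. An odd kernel has no zero frequency. So there is an odd translation invariant polynomial $\cP$ with $\mathcal A\cP=\cQ$, and its kernels satisfy
\begin{equation}\label{ell}
\|\nabla\cP_n\|+\|\nabla^2\cP_n\|\le C\|\cQ_n\| .
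\end{equation}
The kernels with $n\le1$ vanish.

Put $\Gamma(y)=\sum_j\varphi_j'(y)\nabla_j\cP(\eta)$. In the Gaussian limit $\Gamma(0)$ has the kernels $\sqrt n\,\partial_1\cP_n(0,\cdot)$, and $E_{[-20l,20l]}$ restricts each of the variables $y_2,\dots,y_n$ to an interval of length less than $1/R$. We keep only the restriction on $y_2$, and use translation invariance and the embedding $H^1(\T)\subset L^\infty(\T)$. By the symmetry of the kernels and \eqref{ell},
\begin{equation}\label{trace}
\begin{split}
\limsup\|E_{[-20l,20l]}\Gamma(0)\|^2&\le\frac CR\sum_nn\big(\|\partial_1\cP_n\|^2+\|\partial_1\partial_2\cP_n\|^2\big)\\
&\le\frac CR\|\cQ\|^2 .
\end{split}
\end{equation}

Let $\eps>0$. By Proposition \ref{closed} we can choose $g\in\mathcal C^3$ such that, at $m_\infty$, we have $\|\Xi^g\|\le C$ and
\[
\ba^*\Xi^g=G\sM^T+J,\qquad\|PJ\|<\eps .
\]
The function $\phi=\cP(\eta)+L^{-3/2}\sum_x\Gamma(x/L)\cdot\theta_xg$ is odd and translation invariant. It satisfies $L^{3/2}X_0\phi=\Xi^g\Gamma(0)+o(1)$ in $L^2$. Omitting a fixed set of sites from the sums $\eta_j$ changes $\Gamma$ by $o(1)$ in every $L^s$, $s<\infty$. So \eqref{T1}, applied to $\phi$, and \eqref{trace} give
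\begin{equation}\label{up}
\limsup r^{-1}\big|\av{(G\sM^T+J)\Gamma(0),\xi}\big|\le CR^{-1/2}\|\cQ\| .
\end{equation}

In the term with $J$, average over the translations by $|x|\le j$, for a fixed large $j$. Replace $\Gamma(x/L)$ by $\Gamma(0)$, computed without the sites of the box that defines $\Sigma_j(J)$. By the definition of $\Sigma_j$, Lemma \ref{var} and \eqref{apr}, this term contributes at most $C_\cP\,\eps+o(1)$ to \eqref{up}.

In the term with $G$, average over all translations and integrate by parts, using \eqref{G}. It becomes the scalar product of $\bar W$ with
\[
L^{1/2}\sum_x\Big[\frac{u_{x+1}-u_{x-1}}2\cdot\sM^T\Gamma\Big(\frac xL\Big)-\sum_{a=1}^3\theta_xG_a\cdot X_x\Big(\sM^T\Gamma\Big(\frac xL\Big)\Big)_a\Big].
\]
After a summation by parts, the first part is $\sum_j\alpha_j\eta_j\cdot\sM^T\nabla_j\cP+o(1)$ in $L^2$. In the second part, $X_x\eta_i=L^{-3/2}\varphi_i'(x/L)\Xi^0_x+O(L^{-5/2})$. By the law of large numbers and the identity $\av{G_a,\Xi^0_b}=\chi_{ab}$, this part is $-\sum_j\alpha_j\nabla_j\cdot\sM^T\nabla_j\cP+o(1)$. The whole expression is thus $\mathcal A\cP+o(1)=\cQ+o(1)$. Letting $\eps\to0$ in \eqref{up} proves \eqref{test}, and with it \eqref{small}.

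\emph{Step 3: a Caccioppoli inequality.}
Let $n_0=Rl/48$ and $n\in\{n_0,8n_0\}$. Apply Lemma \ref{cut} at scale $n$ to the stationary potential $(E_IW)$ of $E_{[-5n,5n]}\xi$, and let $g_n$ be the odd part of the resulting function. By \eqref{A0}, \eqref{per} and \eqref{loc}, we have $\mathrm t_n(\xi)=o(r)$. Hence \eqref{c1} and \eqref{small} give
\begin{equation}\label{rho}
\|Dg_n-\Phi_n\xi\|\le(CR^{-1/2}+o(1))\,r .
\end{equation}
The form $\xi-Dg_n$ is orthogonal to $\ba\Xi^L$. By \eqref{c2} its scalar product with $\ba\Xi^f$ is $o(r^2)$. So $\av{\xi-Dg_n,\ba\xi}=o(r^2)$. Since $\Phi_n$ is symmetric and commutes with $\ba$,
\[
\av{\xi,(1-\Phi_n)\xi}=\av{(1-\Phi_n)\xi,\ba\xi}=\av{Dg_n-\Phi_n\xi,\ba\xi}+o(r^2).
\]
By \eqref{c2} again, the part $\ba E_{[-n/4,n/4]}\xi$ of $\ba\xi$ contributes $o(r^2)$ on the right. Therefore
\[
\av{\xi,(1-\Phi_n)\xi}\le CR^{-1/2}r\,\|\xi-E_{[-n/4,n/4]}\xi\|+o(r^2).
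\]
The left side dominates both $\|\xi-E_{[-2n,2n]}\xi\|^2$ and $\|(1-\Phi_n)\xi\|^2$. The choice $n=n_0$ gives
\[
\|\xi-E_{[-2n_0,2n_0]}\xi\|\le(CR^{-1/4}+o(1))\,r .
\]
The choice $n=8n_0$ then gives $\|(1-\Phi_{8n_0})\xi\|\le(CR^{-3/8}+o(1))r$.

Put $f'=f+g_{8n_0}$. It is $Rl$-local by \eqref{c3}. By \eqref{rho},
\[
\|\Xi^L-\Xi^{f'}\|=\|\xi-Dg_{8n_0}\|\le(CR^{-3/8}+o(1))\,r .
\]
Lemma \ref{transfer} now gives \eqref{goal}.
\end{proof}

\subsection*{The end of the proof of Proposition \ref{reg}}
We iterate Lemma \ref{improve}, starting from $f=0$. For $l=R^il_0$ and each $m\in K$, this gives $l$-local approximations $\Xi^f$ of $\Xi_b$ and $\Xi^{f^*}$ of $\Xi_a^*$, with errors $O(l^{-1/3})$. Let $L=100l$. By Lemma \ref{transfer} they approximate the periodic correctors on $\T_L$ equally well. The defining orthogonality relations give
\[
\av{\Xi^{f^*},\ba\Xi^f}=\sM_{ab}+\av{\Xi^{f^*}-\Xi_a^*,\ba(\Xi^f-\Xi_b)}=\sM_{ab}+O(L^{-2/3}).
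\]
The same identity holds on the torus, for $\sM^L_{ab}=\av{\Xi_a^0,\ba\Xi_b^L}_m$. Hence
\[
\sup_K|\sM^L-\sM|\le CL^{-2/3},\qquad L=100R^il_0 .
\]

By \eqref{per}, $\sM^L$ is the expectation of a function that does not depend on $m$ and is bounded by $C(1+\cH_{\T_L}/L)^2$. Differentiating the density of $\mu_m$, we see that the derivatives of $\sM^L$ of order $j$ are $O(L^{j/2})$ on $K$. Take for $K$ a ball. By interpolation,
\[
\|\sM^{RL}-\sM^L\|_{C^{5/4}(K)}\le C_jL^{\frac58-\frac23\left(1-\frac5{4j}\right)} .
\]
The exponent is negative for $j>20$. Summing over $i$ shows that $\sM\in C^{5/4}(K)$. \qed

\section{Proof of Theorem \ref{coeffs} and Corollary \ref{heat}}\label{s10}

\subsection{The form of the equations}
Fix $m$, with mean momentum $p$. Take as a basis of the conserved quantities $k_x$, $p_x$ and the heat $q_x=e_x-\tau k_x-p\,p_x$. In this basis $\partial_y\la$ has the coordinates $(\partial_y\tau/T,\ \partial_yp/T,\ \partial_yT/T^2)$.

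A common shift of the momenta commutes with $Y_x$ and $Z_x$. In this basis the transport matrix therefore depends only on $(\tau,T)$, and we may take $p=0$. The reversal $p_x\mapsto-p_x$ preserves $Y_x$, changes the sign of $Z_x$, and exchanges $\ba$ and $\ba^*$. Hence $\sM_{ab}=\eps_a\eps_b\sM_{ba}$, with $\eps=(1,-1,1)$.

Let $F=\sum_xx\,u^b_x+\sum_x\theta_xf$, where $u^b$ is one of the three basis quantities. For a one-site function $h$ we have
\begin{equation}\label{grad}
\tfrac12\av{h(\omega_1)-h(\omega_{-1}),F}=\operatorname{Cov}(h,u^b).
\end{equation}
A direct computation gives $X_0\cdot\ba^*\Xi^0_k=\frac12(h(\omega_1)-h(\omega_{-1}))$ with $h(\omega_0)=p_0-\ga'V'(k_0)$. So $\sM_{kb}=-\operatorname{Cov}(h,u^b)$. By integration by parts, the covariances of $V'(k_0)$ with $k_0,p_0,q_0$ are $T,0,0$. With \eqref{coef}, the transport matrix in this basis is
\[
\begin{pmatrix}\ga'T&-T&0\\ T&\nu T&\sigma T^2\\ 0&-\sigma T^2&\kappa T^2\end{pmatrix}.
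\]
Thus \eqref{pde2} is \eqref{pde}. The regularity of $\nu,\sigma,\kappa$ is Proposition \ref{reg}.

\subsection{Proof of (\ref{bounds})}
Here the constants depend only on $c_\pm$. For each entry of the corrector, $\xi=\Xi-\Xi^0$ satisfies $\|\xi\|^2=-\av{\xi,\ba\Xi^0}$. So $\|\xi\|$ is at most the norm of the projection of $\ba\Xi^0$ onto $\gE$.

For the heat we have $\|\Xi_q^0\|^2\le C(\ga+\ga')T^2$ and
\[
\av{Df,(\ba-1)\Xi_q^0}=\sum_x\av{\theta_xf,Z_0q_1}.
\]
Let $\pi_x=V'(k_x)-\tau$. Then $Z_0q_1=\pi_0p_1-p_0\pi_1$. After a shift of its second term, this becomes $\pi_0(p_1-p_{-1})=Y_0(\pi_0p_0)$. This is the place where the absence of sound is felt. The last display is therefore at most $CT\ga^{-1/2}\|Df\|$ in absolute value, and
\[
\kappa T^2=\|\Xi_q\|^2\le C(\ga+\ga'+\ga^{-1})T^2 .
\]
For the lower bound, $\frac12(p_1^2-p_{-1}^2)$ has mean zero on the orbits of $Y_0$. So it equals $Y_0g$ with $\|g\|\le CT$. By \eqref{grad}, $T^2\le CT\ga^{-1/2}\|\Xi_q\|$, that is, $\kappa\ge\ga/C$.

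For the momentum, write $\Xi^0_p=\Xi^Y+\Xi^Z$, where $\Xi^Y$ has only the first coordinate and $\Xi^Z$ only the other two. Then $\|\Xi^Y\|^2=3\ga T$ and $\|\Xi^Z\|^2\le C\ga'T$. The functions $X_0\cdot\Xi^Y$ and $X_0\cdot(\ba-1)\Xi^0_p$ are multiples of $p_1-p_{-1}$ and of $\pi_1-\pi_{-1}$. By \eqref{grad}, the forms $\Xi^Y$ and $(\ba-1)\Xi_p^0$ are thus orthogonal to $\gE$ and to $\Xi_q$. Consequently $\|\Xi_p-\Xi_p^0\|\le\|\Xi^Z\|$, and
\[
\nu T=3\ga T+\|\Xi_p-\Xi^Y\|^2\le(3\ga+C\ga')T,\qquad\sigma T^2=\av{\Xi^Z,\Xi_q}.
\]
The Cauchy--Schwarz inequality finishes the proof of \eqref{bounds}.

\subsection{Classical solutions}
The matrix $\mathsf D=\sM\chi^{-1}$ is similar to $\chi^{-1/2}\sM\chi^{-1/2}$, whose symmetric part is positive definite. So \eqref{pde2} is parabolic in the sense of Petrovskii. We may assume that $\alpha\le1/4$.

Consider the functions $\tilde U$ on $[0,t_0]\times\T$ with $\tilde U(0)=U_0$, such that $\tilde U-U_0$ and $\partial_y(\tilde U-U_0)$ lie in a small closed ball of the parabolic H\"older space $C^{\alpha/2,\alpha}$. To each of them assign the solution of
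\[
\partial_tU=\mathsf D(\tilde U)\,\partial_y^2U+\partial_y[\mathsf D(\tilde U)]\,\partial_y\tilde U,\qquad U(0)=U_0 .
\]
By Proposition \ref{reg}, the coefficient and the source are bounded in $C^{\alpha/8,\alpha/4}$. The Schauder estimates for linear parabolic systems \cite[Ch.~VII]{LSU} then bound $U$ in $C^{1+\alpha/8,2+\alpha/4}$, uniformly in $t_0\le1$. For small $t_0$ the map $\tilde U\mapsto U$ is therefore a continuous compact map of this convex set into itself. Its fixed point is a classical solution. This completes the proof of Theorem \ref{coeffs}.

Suppose finally that $V$ is even. Then $k=0$ corresponds to $\tau=0$, and the symmetry $\omega\mapsto-\omega$ gives $\sigma(0,T)=0$. So $(0,0,e)$ solves \eqref{pde} whenever $e$ solves the equation of Corollary \ref{heat}. That equation is scalar, and its diffusivity is positive and of class $C^{5/4}$. By the maximum principle and \cite[Ch.~V]{LSU}, it has a classical solution for all times. Theorem \ref{main} now gives Corollary \ref{heat}. \qed

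\end{document}
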